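\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\epsilon}
\newcommand{\M}{\mathsf M}
\newcommand{\dl}{\mathsf d}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\Piv}{\operatorname{Piv}}
\newcommand{\nc}{\mathrm{nc}}

\title{Joint scaling limit of dynamical and near-critical percolation on random triangulations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gwynne, Holden and Sun proved that a Boltzmann triangulation carrying one critical site percolation converges, in the metric and peanosphere senses jointly, to a Brownian disk decorated by CLE$_6$. Holden and Sun extended this to independent percolations on the same map. We prove joint convergence in both senses for dynamical percolation observed at any finite number of times. No pivotal cutoff is imposed, and the loop ensembles converge as a process to Liouville dynamical percolation. We also prove that the loop-decorated map converges throughout the near-critical window $p=\frac12+O(n^{-1/4})$. Both limits were conjectured by Garban, Holden, Sep\'ulveda and Sun. As a consequence, the noise sensitivity threshold is exactly of order $n^{-1/4}$.
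\end{abstract}

\section{Introduction}

\subsection{Overview}

A percolated triangulation can be studied as a metric measure space decorated by curves. It can also be studied through the two-dimensional walk that encodes it, whose convergence is called peanosphere convergence. We first recall what is known in these two senses.
\medskip

\noindent\textbf{One percolation.} Gwynne, Holden and Sun \cite{GHS}, building on \cite{GM1,BHS,AHS}, proved that the two convergences hold jointly at $p=1/2$. The limit is a Brownian disk, or equivalently a $\sqrt{8/3}$-Liouville quantum gravity disk \cite{MS}, together with a CLE$_6$, its space-filling SLE$_6$, and the boundary length process of this curve.
\medskip

\noindent\textbf{Independent percolations.} Holden and Sun \cite{HS} proved that independent critical percolations on one map converge to independent CLE$_6$'s on one disk. Their tool is a dynamics with a cutoff, in which only macroscopically pivotal vertices may change color.
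\medskip

\noindent\textbf{Dynamical and near-critical percolation.} On the triangular lattice, Garban, Pete and Schramm \cite{GPS1} constructed the scaling limits of these two models, following a proposal of \cite{CFN}. Their key step is a stability theorem, which shows that the cutoff is harmless. Yao \cite{Yao} recently upgraded the near-critical limit from quad crossings to loops. Garban, Holden, Sep\'ulveda and Sun \cite{GHSS} built versions of both limits in which the updates are driven by a Liouville measure. They conjectured \cite[Section 1.2]{GHSS} that these describe the corresponding models on random planar maps; see also \cite{MR} for a prediction about the near-critical interface. The lattice proofs of stability use multiscale arm estimates down to the mesh size, which are not available on a random map.
\medskip

In this paper we prove stability on random triangulations by a different argument, and we deduce both scaling limits.

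\subsection{Main results}

Fix $\mathfrak l>0$ and integers $\ell^n\sim\mathfrak l\sqrt{3n/2}$. Let $\M^n$ be a Boltzmann triangulation of the $\ell^n$-gon: multiple edges are allowed, self-loops are not, and each inner vertex has weight $2/27$. Let $d^n,\mu^n,\xi^n$ be its graph distance, area measure and boundary curve, rescaled as in \cite[Section 3.1]{GHS}. They converge to a Brownian disk $(H,d,\mu,\xi)$ of boundary length $\mathfrak l$.

A \emph{coloring} $\sigma$ makes each inner vertex red or blue. The boundary is red unless stated otherwise. We write $\Gamma(\sigma)$ for the collection of interface loops of $\sigma$, oriented with red on the left. We write $\eta(\sigma)$ and $Z(\sigma)$ for its space-filling exploration and its encoding walk, rescaled as in \cite[Theorem 3.13]{GHS}.

Let $\omega^n$ be a Bernoulli-$\frac12$ coloring of $\M^n$, and give each inner vertex an independent Poisson clock of rate $n^{-1/4}$. \emph{Dynamical percolation} $(\omega^n_t)_{t\ge0}$ starts from $\omega^n$ and resamples a vertex with a fair coin whenever its clock rings.

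\begin{thm}\label{thm-dyn}
There is a c\`adl\`ag process $(\Gamma_t)_{t\ge0}$ of CLE$_6$'s on $H$ with the following property. Let $\eta'_t$ and $Z'_t$ be the space-filling SLE$_6$ and the boundary length process of $\Gamma_t$. For all $t_1,\dots,t_k\ge0$, the following convergences in law hold jointly.
\begin{enumerate}
\item $(\M^n,d^n,\mu^n,\xi^n,\eta(\omega^n_{t_1}),\dots,\eta(\omega^n_{t_k}))\to(H,d,\mu,\xi,\eta'_{t_1},\dots,\eta'_{t_k})$ in the Gromov--Hausdorff--Prokhorov--uniform topology.
\item $Z(\omega^n_{t_i})\to Z'_{t_i}$ in the uniform topology, for each $i$.
\item $(\Gamma(\omega^n_t))_{t\ge0}\to(\Gamma_t)_{t\ge0}$ in the Skorokhod topology for processes of loop ensembles.
\end{enumerate}
\end{thm}

The case $k=1$ of the first two assertions is the main theorem of \cite{GHS}. The limit is Liouville dynamical percolation (Remark~\ref{rmk-ldp}).

The same clocks define the monotone coupling $(\omega^{n,\nc}_\lambda)_{\lambda\in\R}$. For $\lambda\ge0$, start from $\omega^n$ and make red every vertex whose clock rings in $[0,\lambda]$. For $\lambda<0$, make blue every vertex whose clock rings in $[0,|\lambda|)$. The result is Bernoulli percolation with red density $\frac12+(\frac\lambda2+o(1))n^{-1/4}$.

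\begin{thm}\label{thm-nc}
Jointly with the convergence in Theorem~\ref{thm-dyn}, the process $(\Gamma(\omega^{n,\nc}_\lambda))_{\lambda\in\R}$ converges in law to a c\`adl\`ag process $(\Gamma^\nc_\lambda)_{\lambda\in\R}$ of loop ensembles on $H$. For Bernoulli-$p_n$ percolation on $\M^n$ the following hold.
\begin{enumerate}
\item If $2n^{1/4}(p_n-\frac12)\to\lambda\in\R$, then the loop-decorated map converges to $H$ decorated by $\Gamma^\nc_\lambda$. For $\lambda=0$ this is a CLE$_6$.
\item If $n^{1/4}|p_n-\frac12|\to\infty$, then the largest $d^n$-diameter of a cluster of inner vertices of the minority color tends to $0$ in probability.
\end{enumerate}
\end{thm}

Theorem~\ref{thm-precise} constructs the limits and gives the precise form of the convergence. We do not prove that the space-filling curve and the walk converge uniformly in $t$, or that they converge for $p_n\ne1/2$. In those two situations our results concern the loops.

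\subsection{Application to noise sensitivity}

Together with the ergodicity theorem of \cite{HS}, Theorem~\ref{thm-dyn} covers every time scale.

\begin{cor}\label{cor-noise}
Let $t^n_1\le\dots\le t^n_k$ satisfy $t^n_{i+1}-t^n_i\to s_i\in[0,\infty]$. Then the map and the loops, space-filling curves and walks at these times converge jointly in law. In the limit, the infinite gaps cut the indices into blocks. The blocks are conditionally independent given $H$, and each is distributed as in Theorem~\ref{thm-dyn} with time gaps $s_i$. For $k=2$, the two limiting CLE$_6$'s are a.s.\ equal if and only if $s_1=0$, and conditionally independent given $H$ if and only if $s_1=\infty$.
\end{cor}

\subsection*{Outline}

Mark the vertices whose clocks ring in a bounded time interval. In Section~\ref{sec-discrete} we show by peeling that a crossing event depends on the colors of only a tight number of marked vertices, which we call relevant. We also show that these vertices span a planar skeleton that guides the interfaces of every recoloring. Section~\ref{sec-continuum} lists the known results that we use and states the precise theorem. Section~\ref{sec-clusters} shows that unmarked clusters are small when the marks are dense, which makes the faces of the skeleton small. In Section~\ref{sec-limit} we observe that flipping relevant vertices preserves the critical law exactly. This forces them to be macroscopically pivotal at time $0$, and the main results follow. Section~\ref{sec-cons} contains the consequences.

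Approximating the dynamics by finitely many pivotal flips is the strategy of \cite{CFN,GPS1}. The idea of describing a configuration by a planar network of small, very subcritical clusters comes from \cite{GPS2} and, for loops, from \cite{Yao}.

\subsubsection*{Basic notation}

We write $c,C$ for positive constants that may change from line to line. The coloring $\sigma^A$ is $\sigma$ with the vertices of $A$ flipped. A statement holds \emph{with high probability} (w.h.p.) if, for each $\zeta>0$, its constants can be chosen so that it has probability at least $1-\zeta$ for all large $n$. Constants are chosen in order of appearance. A quantity is \emph{macroscopic} if w.h.p.\ it exceeds a positive constant.

\section{Discrete preliminaries}\label{sec-discrete}

\subsection{Peeling with a general parameter}

Let $T_m$ be a Boltzmann triangulation of the $(m+2)$-gon, and let $|T_m|$ be its number of inner vertices. We use the following facts from \cite{AS,Ang}. There are
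\[
\varphi_{k,m}=\frac{2^{k+1}(2m+1)!\,(2m+3k)!}{m!^2\,k!\,(2m+2k+2)!}
\]
triangulations with $k$ inner vertices. The partition function is $9^mz_m$, where $z_m=\frac{9}{4^{m+1}}\frac{(2m)!}{m!(m+2)!}$ is decreasing and asymptotic to $cm^{-5/2}$. Finally, $\E|T_m|=(m+1)(2m+1)/3$.

We have $(2/27)^k\varphi_{k,0}\le C(k+1)^{-5/2}$ and
\[
\frac{\varphi_{k,m}}{\varphi_{k,0}}=\frac{(2m+1)!}{m!^2}\Big(\frac94\Big)^m\prod_{i=1}^{2m}\Big(1-\frac{6+i}{6k+6+3i}\Big).
\]
Hence $\P[|T_m|=k]\le C(m+1)^3(k+1)^{-5/2}e^{-m^2/(3(k+m+1))}$. Summing over $k$ gives
\begin{equation}\label{eq-vol}
\P[|T_m|\ge y]\le C(m+1)^3y^{-3/2},\qquad \P[\#\cV(T_m)\le y]\le Ce^{-m^2/(6y)}.
\end{equation}
For the second bound, note that the sum over all $k$ stays bounded when the exponent is halved.

Let the inner vertices be red with probability $p$. A peeling step reveals the triangle at the current edge, which has a red left endpoint and a blue right endpoint. We record the step as $(1,0)$ or $(0,1)$ if the third vertex is a new red or blue vertex. We record it as $(-k,0)$ or $(0,-k)$ if the third vertex lies $k$ edges to the left or right along the boundary and we discard the piece on that side. The unexplored pieces are always independent Boltzmann triangulations with i.i.d.\ inner colors.

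The \emph{free walk} $(L,R)$ starts at $0$ and has i.i.d.\ steps of these four types, with probabilities $\frac23p$, $\frac23(1-p)$, $\pi_k$, $\pi_k$, where $\pi_k=z_{k-1}/9$. Here $\sum\pi_k=\frac16$ and $\sum k\pi_k=\frac13$. Taking ratios of partition functions, we see that a sequence of $s$ steps which can be carried out in $T_m$ has probability
\begin{equation}\label{eq-doob}
(\text{its probability for the free walk})\times z_{m+L_s+R_s}/z_m .
\end{equation}
The coordinates $L$ and $R$ have drifts $\pm\frac23(p-\frac12)$. Suppose that $j^{1/2}(p-\frac12)$ converges as $j\to\infty$, and rescale time by $j^{3/2}$ and space by $j$. Then the free walk converges to a pair of independent spectrally negative $3/2$-stable processes with constant drifts.

A \emph{quad} is a triangulation of a polygon whose boundary vertices are divided into four nonempty consecutive arcs $A_1,\dots,A_4$. We color $A_1,A_3$ red and $A_2,A_4$ blue. Let $f$ be the indicator that a red path joins $A_1$ to $A_3$. Then $f=0$ exactly when a blue path joins $A_2$ to $A_4$.

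\begin{lem}\label{lem-cross}
Fix $\delta>0$. Consider Boltzmann quads with perimeter at most $\sqrt n/\delta$ and $\#A_1,\#A_3\ge\delta\sqrt n$, and let $n^{1/4}(p-\frac12)\to\lambda$. Then $\liminf_n\P[f=1]$ tends to $1$, uniformly in the arcs, in each of the following regimes:
\begin{enumerate}
\item $\lambda\to+\infty$;
\item $\lambda\in\R$ is fixed, $\#A_2\le\beta\sqrt n$, and $\beta\to0$.
\end{enumerate}
\end{lem}
\begin{proof}
Stop the free walk when first $R\le-\#A_2$. In both regimes this takes time $o(n^{3/4})$ in probability. In the first this is due to the drift. In the second it holds because the stable process with drift becomes negative immediately. Up to such a time the centered walk is $o(\sqrt n)$. So $-\min L$, the final value of $L+R$, and the final jump are all $o(\sqrt n)$. These steps can be carried out in the quad, starting at the edge between $A_1$ and $A_2$. The last triangle reaches $A_3$, so $f=1$. The factor in \eqref{eq-doob} tends to $1$.
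\end{proof}

\subsection{Exponential moments for pivotal vertices}

Suppose that $\partial T_m$ consists of a red arc $u_0,\dots,u_l$ and a blue arc with $r=m-l$ edges. Peel along the interface, starting next to $u_0$. Say that $u_i$ is \emph{hit} if the interface crosses an edge at $u_i$. Equivalently, $u_i$ is adjacent to the blue cluster of the blue arc. Let $N$ be the number of vertices $u_i$ that are hit.

\begin{lem}\label{lem-hits}
There is $c_0>0$ such that $\E[e^{\theta N}]\le2e^{C\theta^2l}$ whenever $|p-\frac12|\le\theta\le c_0$, for all $l$ and $r$.
\end{lem}
\begin{proof}
We first show that if $l\ge4j$ and $|p-\frac12|\le j^{-1/2}\wedge\frac14$, then
\begin{equation}\label{eq-skip}
\P[\text{none of $u_1,\dots,u_j$ is hit}]\ge cj^{-1/2}.
\end{equation}
The first triangle reaches $u_{j+1}$ with probability at least $\pi_{j+1}$, so we may assume that $j$ is large.

Let $s\in[j^{3/2},2j^{3/2}]$ be an integer. Let $B_s$ be the event that each cyclic interval of the first $s$ steps of the free walk has its sum in $[-j,j]^2$. This event is invariant under cyclic shifts, and it holds if the walk stays in $[-j/3,j/3]^2$. The steps of $L$ are at most $1$, so the cycle lemma gives
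\[
\P[B_s,\ L_1,\dots,L_s>0]=s^{-1}\E[L_s^+;B_s]\ge cj^{-1/2}.
\]
Here we used that the limiting process has positive probability to stay near a given linear path, uniformly for bounded drifts.

Require in addition that step $s+1$ is $(-k,0)$ with $2j<k\le3j$, which has probability at least $cj^{-3/2}$. The resulting events are disjoint for different $s$, so their union has probability at least $cj^{-1/2}$. On this union, stop the walk when first $L<0$ or $R<-r$. The stopped sequence can be carried out in $T_m$. Its last triangle reaches $u_i$, where $j<i\le3j$ in the first case and $i>l-j\ge3j$ in the second. So $u_1,\dots,u_j$ are never hit, and different stopped sequences give disjoint events. The factor in \eqref{eq-doob} is at least $z_{2m}/z_m\ge c$. This proves \eqref{eq-skip}.

Now let $a\ge1$ be an integer with $|p-\frac12|\le a^{-1/2}\wedge\frac14$. For $j\le a$, a \emph{$j$-block} is an interval of at most $j$ indices, all at most $l-4j$. Vertices are hit in increasing order. By \eqref{eq-skip} and the Markov property, each hit in a $j$-block is the last one there with conditional probability at least $cj^{-1/2}$. So the number of hits in the block is conditionally dominated by a geometric variable of mean $C\sqrt j$.

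Let $I$ be any interval of at most $a$ indices, and let $N_I$ be its number of hits. Splitting $I$ dyadically according to the distance from $l$ gives at most one $a$-block, at most four $2^i$-blocks for each $2^i<a$, and at most four more indices. By Minkowski's inequality, the conditional $L^k$ norm of $N_I$ is at most $Ck\sqrt a$. Here we condition on the exploration up to the first hit of an index at least $\min I$. Hence the conditional expectation of $e^{c_0N_I/\sqrt a}$ is at most $2$, for some $c_0\le\frac14$. Take $a=\lfloor(c_0/\theta)^2\rfloor$ and multiply over consecutive intervals. This gives $\E[e^{\theta N}]\le2^{1+l/a}$.
\end{proof}

In a quad, let $\Piv$ be the set of inner vertices whose flip changes $f$.

\begin{lem}\label{lem-piv}
For a Boltzmann quad $T$ with any arc lengths, and $|p-\frac12|\le\theta\le c_0/2$,
\[
\E\big[e^{\theta\#\Piv};\ f=1,\ \#\cV(T)\le y\big]\le Ce^{C\theta^4y}.
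\]
\end{lem}
\begin{proof}
Peel along the interface that starts between $A_1$ and $A_2$, until a triangle reaches $A_3\cup A_4$. We have $f=1$ exactly when it reaches $A_3$. In that case let $T'$ be the unexplored piece containing $A_4$. It is a Boltzmann triangulation of some perimeter $m'+2$. Its boundary consists of $A_4$ and a red arc, and this arc contains a crossing from $A_1$ to $A_3$. So every pivotal vertex lies on the red arc and is adjacent in $T'$ to the blue cluster of $A_4$. Thus $\#\Piv$ is at most the variable $N$ for $T'$. By Cauchy--Schwarz, Lemma~\ref{lem-hits} and \eqref{eq-vol}, the conditional expectation given the exploration is at most
\[
C\exp\big(C\theta^2m'-m'^2/(12y)\big)\le Ce^{C\theta^4y}.\qedhere
\]
\end{proof}

\subsection{Relevant vertices and the skeleton}

Let $X$ be a set of inner vertices of a colored quad. We call these vertices \emph{marked}. Keep the unmarked colors fixed, and regard $f$ as a function of the colors on $X$. A marked vertex is \emph{relevant} if it is pivotal for $f$ under some coloring of $X$. The set $\cR$ of relevant vertices does not depend on the colors on $X$, and $f$ depends only on the colors on $\cR$.

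\begin{lem}\label{lem-rel}
Take Bernoulli-$\frac12$ percolation on a Boltzmann quad $T$, and mark the inner vertices independently with probability $q\le c_0/10$. Then $\E[\#\cR;\ \#\cV(T)\le y]\le Ce^{Cq^4y}$.
\end{lem}
\begin{proof}
Making all marked vertices blue gives percolation with $p=(1-q)/2$. Since $f$ is monotone, $\cR$ is the union of the minimal sets $S\subset X$ that yield $f=1$ when made red. Condition on $T$ and fix a set $S$ of inner vertices. Let $E_S$ be the event that, after making $S$ red, we have $f=1$ and $S\subset\Piv$. This event depends only on the vertices outside $S$. So the probability that $S$ is a minimal subset of $X$ equals
\[
q^{\#S}\,\P_p[E_S]=(q/p)^{\#S}\,\P_p[f=1,\ S\subset\Piv].
\]
Multiply by $\#S\le2^{\#S}$ and sum over $S$. This gives $\E[\#\cR\mid T]\le\E_p[(1+2q/p)^{\#\Piv};f=1\mid T]$. Now apply Lemma~\ref{lem-piv} with $\theta=5q$.
\end{proof}

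The next lemma is deterministic. An \emph{island} is a monochromatic cluster of unmarked vertices of the quad, boundary vertices included. It is \emph{essential} if it contains one of the arcs $A_i$ or is adjacent to at least two relevant vertices.

\begin{lem}\label{lem-skeleton}
Suppose that $f$ is not constant, that no two relevant vertices are adjacent, and that each relevant vertex is adjacent to at most two essential islands of each color. Then the quad has a connected subgraph $\Sigma$, the \emph{skeleton}, with the following properties.
\begin{enumerate}
\item $\Sigma$ consists of the boundary cycle, four edges at each relevant vertex, and a spanning tree of each essential island. The tree of the island of $A_i$ contains the arc $A_i$.
\item Each inner face of $\Sigma$ is bounded by a walk along one red tree, a walk along one blue tree, and at most four more edges.
\item For every coloring of $X$, the interfaces inside a face form a single arc and possibly some closed loops. The edges at which this arc enters and exits depend only on the colors on $\cR$.
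\end{enumerate}
\end{lem}
\begin{proof}
Let $v\in\cR$, and color $\cR\setminus\{v\}$ so that $v$ is pivotal. Making $v$ red and $X\setminus\cR$ blue gives a simple red crossing through $v$. Making $v$ blue and $X\setminus\cR$ red gives a simple blue crossing through $v$. These paths meet only at $v$, so they cross there. Their four edges at $v$ lead to essential islands of alternating colors, which are distinct because $v$ is pivotal. We take these as the four edges of $\Sigma$ at $v$, and choose the trees as in the first assertion.

Let $G$ be the graph whose vertices are the essential red islands, in which each $v\in\cR$ is an edge joining its two red islands. Define $G^*$ in the same way from the blue islands. Making $X\setminus\cR$ blue, we see that $f=1$ if and only if the red edges of $G$ connect the islands of $A_1$ and $A_3$. Similarly, $f=0$ if and only if the blue edges of $G^*$ connect the islands of $A_2$ and $A_4$. In each graph, add an edge $e$ between these two terminal islands.

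By relevance, every edge of either graph lies on a cycle through $e$. So the two graphs and their cycle matroids are connected. The cycles of $G^*+e$ through $e$ are exactly the minimal cuts of $G+e$ containing $e$. Indeed, both correspond to the minimal subsets of $\cR$ that force $f=0$ when they are blue. By a theorem of Lehman \cite{Leh}, a connected matroid is determined by its circuits through one element. The two matroids are therefore dual, and their ranks add up to $\#\cR+1$. Hence there are $\#\cR+3$ essential islands.

Contracting the trees of $\Sigma$ leaves a connected plane graph with $2\#\cR+3$ vertices and $4\#\cR+4$ edges. So $\Sigma$ has $2\#\cR+2$ inner faces. A \emph{junction} is a corner of $\Sigma$ at a relevant vertex, or one of the four boundary edges between two arcs. There are $4\#\cR+4$ junctions. Around a face, the junctions are the places where we pass between a red tree and a blue tree. Each inner face thus has a positive even number of junctions, and by counting it has exactly two. This proves the second assertion.

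In any coloring, each junction has exactly one bichromatic edge, and this edge is determined by the colors on $\cR$. Tree edges are monochromatic. So interfaces cross the boundary of each face exactly twice, which proves the third assertion.
\end{proof}

\section{Precise scaling limit statement and continuum background}\label{sec-continuum}

\subsection{Known convergence results}

By \cite{MS}, the Brownian disk determines a conformal parametrization by $\overline\D$. We normalize it using $\xi(0),\xi(\mathfrak l/3),\xi(2\mathfrak l/3)$ and identify $H$ with $\overline\D$. The metric $d$ induces the Euclidean topology, and $\mu$ charges every open set. A CLE$_6$ on $H$ is a CLE$_6$ in $\D$ that is independent of $(d,\mu,\xi)$.

The \emph{area} of a discrete loop is the $\mu^n$-mass that it surrounds. A vertex $v$ is \emph{$\ep$-pivotal} for $\sigma$ if the symmetric difference of $\Gamma(\sigma)$ and $\Gamma(\sigma^v)$ contains at least three loops of area at least $\ep$. Let $\nu^n_\ep$ give mass $n^{-1/4}$ to each $\ep$-pivotal vertex of $\omega^n$.

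\begin{thm}[\cite{GHS,BHS}]\label{thm-ghs}
There is a coupling of $(\M^n,\omega^n)_{n\ge1}$ with $H$ and a CLE$_6$ $\Gamma$ on $H$, in which all the spaces lie isometrically in one compact space $(W,D)$ and the following hold.
\begin{enumerate}
\item Almost surely $\M^n\to H$, $\mu^n\to\mu$, $\xi^n\to\xi$, $\eta(\omega^n)\to\eta'$, $Z(\omega^n)\to Z'$ and $\Gamma(\omega^n)\to\Gamma$, with macroscopic loops matched one to one. The pair $(H,\Gamma)$ determines $(\eta',Z')$.
\item For each $\ep>0$, the measure $\nu^n_\ep$ converges weakly in probability to a finite measure $\nu_\ep$ determined by $(H,\Gamma)$. This measure has no atoms and is carried by points of $\D$ through which $\Gamma$ passes exactly twice.
\item If $v^n$ and $v$ are sampled from these measures and coupled so that $v^n\to v$, then $\Gamma((\omega^n)^{v^n})\to\Gamma^v$ in probability. Here $\Gamma^v$ is obtained by exchanging the continuations of the two passages through $v$.
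\end{enumerate}
\end{thm}

The first assertion is \cite[Theorems 3.13 and 6.1]{GHS}. The matching and the measurability appear in the proofs of Theorem 6.1 and Lemma 6.6 there. The other assertions are \cite[Propositions 6.3 and 6.4]{GHS}. The measure $\nu_\ep$ is built in \cite{BHS} by pushing local times forward along SLE$_6$ curves, which have no triple points, so it has no atoms.

\begin{thm}[\cite{HS}]\label{thm-hs}\
\begin{enumerate}
\item For conditionally independent Bernoulli-$\frac12$ colorings of $\M^n$, the loop-decorated maps converge jointly in law to one Brownian disk with independent CLE$_6$'s.
\item Consider the dynamics in which a clock ring at $v$ is ignored unless $v$ is $\ep$-pivotal at that moment. Observe the loop-decorated map at times $\tau,2\tau,\dots$, where $\tau>0$ is a constant fixed by the normalization. As $n\to\infty$ and then $\ep\to0$, this sequence converges in law to one Brownian disk with a sequence of CLE$_6$'s that is stationary and ergodic given the disk.
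\end{enumerate}
\end{thm}

The first assertion is \cite[Theorem 1.6]{HS}. The second is the main step in its proof and rests on \cite{GHSS}. We use the second assertion only for Corollary~\ref{cor-noise}.

\subsection{The embedding}

\begin{lem}\label{lem-embed}
Fill in the triangles of $\M^n$ to obtain a closed disk. In the coupling of Theorem~\ref{thm-ghs}, there are homeomorphisms $\phi^n$ from this disk onto $H$ such that $D(x,\phi^n(x))\to0$ uniformly over the points $x$ of the metric graph $\M^n$.
\end{lem}
\begin{proof}
Fix $\delta>0$. Draw in $H$ a finite $3$-connected cubic graph $G$ with outer cycle $\partial H$ and with inner faces of $d$-diameter less than $\delta$. Since $\M^n$ is geodesic, we can approximate the inner edges of $G$ uniformly by paths in $\M^n$. We approximate the outer edges by arcs of $\xi^n$. For large $n$, two such paths can meet only near a common endpoint of their edges. Erase loops, and trim the three paths near each vertex to a tripod, keeping $\partial\M^n$ intact. This gives a subdivision $G^n\subset\M^n$ of $G$ with outer cycle $\partial\M^n$, in which each edge is within $\delta$ of its counterpart.

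A $3$-connected planar graph has a unique embedding, so the faces of $G^n$ and $G$ correspond. Extend a homeomorphism $G^n\to G$ over the faces by the Schoenflies theorem. Any $x\in\M^n$ is joined to $G^n$ by a path of length $O(\delta)$, and this path first meets $G^n$ on the boundary of the face containing $x$. So $x$ is moved by $O(\delta)$. Now let $\delta\to0$ slowly.
\end{proof}

From now on $\M^n$ is drawn in $\overline\D$ by $\phi^n$, and distances and diameters are Euclidean. The triangles have diameters tending to $0$. Whether a distance is macroscopic, or tends to $0$, is the same for the Euclidean metric and for $d^n$. Such statements therefore depend only on the law of the decorated map. Let $\cF$ be the $\sigma$-algebra generated by the coupling and the embeddings. Whenever we add randomness to $\M^n$, its conditional law given $\cF$ will be its usual law given $\M^n$.

For two loop ensembles, let $\dl$ be the infimum of those $\delta$ for which there is a partial matching of their loops such that matched loops are within uniform distance $\delta$, modulo reparametrization, and unmatched loops have diameter at most $2\delta$. This is a complete separable metric on multisets of nonconstant loops in $\overline\D$ having finitely many loops above each positive diameter. Once constant loops are adjoined, convergence for $\dl$ implies the loop convergence of \cite[Section 6.1]{GHS}.

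\begin{remark}\label{rmk-transfer}
Suppose that $(\M^n,\sigma^n)$ has the same law as $(\M^n,\omega^n)$. Then $(\Gamma(\sigma^n),\eta(\sigma^n),Z(\sigma^n))$ is tight in our embedding, because tightness of loop counts and of moduli of continuity is intrinsic. Any subsequential limit in law, taken jointly with $H$, has the law of $(H,\Gamma,\eta',Z')$. Indeed, this is true up to isometry by Theorem~\ref{thm-ghs}, and $H$ determines its parametrization and has no nontrivial isometry preserving $\mu$ and $\xi$ (\cite{MS} and \cite[Proposition 7.3]{GM2}). For the same reason, the first assertion of Theorem~\ref{thm-hs} holds in our embedding.
\end{remark}

\subsection{The limiting processes}

Let $\ep$ range over negative powers of $2$. Then $\nu_\ep$ increases to a $\sigma$-finite measure $\nu$ as $\ep\to0$. Given $\cF$, take a Poisson process of triples (position, time, coin) with intensity $\nu\otimes dt\otimes(\text{fair coin})$. We build it from independent layers, one for each increment of $\nu_\ep$. Fix $K>0$. Let $\cX$ be the set of positions with time at most $K$, and let $\cX_\ep$ be the finite subset coming from $\nu_\ep$.

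In the discrete model, let $X$ be the set of vertices whose clocks ring by time $K$. These are our marks. They are independent of $\omega^n$ and have density $q=1-e^{-Kn^{-1/4}}$. Let $X_\ep$ be the set of marked $\ep$-pivotal vertices of $\omega^n$.

By Theorem~\ref{thm-ghs} we can couple the Poisson processes layer by layer so that the following holds for all $K$ and $\ep$. With probability tending to $1$, the rings at $X_\ep$ up to time $K$ are in bijection with $\cX_\ep$, with equal times and coins, and the positions converge. The points of $\cX$ are distinct because $\nu$ has no atoms. For finite $A\subset\cX$, let $\Gamma^A$ be obtained from $\Gamma$ by exchanging continuations at every point of $A$.

\begin{lem}\label{lem-finite}
For $A\subset\cX_\ep$, let $A^n\subset X_\ep$ be the corresponding set. Then $\max_{A\subset\cX_\ep}\dl(\Gamma((\omega^n)^{A^n}),\Gamma^A)\to0$ in probability. Moreover, with probability tending to $1$, the vertex corresponding to $v\in\cX_\ep$ has a color in $\omega^n$ that is determined by $(\Gamma,v)$. We call it the color of $v$.
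\end{lem}
\begin{proof}
Take small disjoint disks around the points $v\in\cX_\ep$, and let $v^n\to v$ be the corresponding vertices. For large $n$, the disk around $v$ contains two arcs of $\Gamma(\omega^n)$ that approximate the two passages through $v$. Every other piece of interface next to $v^n$ belongs to a loop inside the disk, since $\Gamma$ has no third passage. Flipping $v^n$ replaces the two arcs by two arcs in the disk with the same starting points and the same set of ending points. Otherwise it changes only loops inside the disk. By the third assertion of Theorem~\ref{thm-ghs}, the ending points are exchanged with probability tending to $1$. Changes in different disks do not interact, and the disks can be taken arbitrarily small. This proves the convergence.

The flip either merges two macroscopic loops or splits one. In the coloring with two loops, $v^n$ belongs to the cluster that both of them border. Its color is therefore determined by whether the flip merges or splits, and by the senses of rotation of the three loops. These senses pass to the limit as winding numbers, because the loops surround area at least $\ep$ and the limiting traces are $\mu$-null.
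\end{proof}

Let $A_t$ be the set of Poisson points with time at most $t$ whose coin differs from their color. For $\lambda\ge0$, let $A^\nc_\lambda$ be the set of blue points with time at most $\lambda$. For $\lambda<0$, let it be the set of red points with time less than $|\lambda|$.

\begin{thm}\label{thm-precise}
For every $K>0$, the following hold in the above coupling.
\begin{enumerate}
\item Almost surely, $\Gamma^{A\cap\cX_\ep}$ converges as $\ep\to0$ to a loop ensemble $\Gamma^A$, uniformly over all $A\subset\cX$. We set $\Gamma_t=\Gamma^{A_t}$ and $\Gamma^\nc_\lambda=\Gamma^{A^\nc_\lambda}$.
\item In probability,
\[
\sup_{t\le K}\dl(\Gamma(\omega^n_t),\Gamma_t)+\sup_{|\lambda|\le K}\dl(\Gamma(\omega^{n,\nc}_\lambda),\Gamma^\nc_\lambda)\to0 .
\]
\item For each $t$, the pair $(H,\Gamma_t)$ has the law of $(H,\Gamma)$. If $t^n\to t$, then $\eta(\omega^n_{t^n})\to\eta'_t$ and $Z(\omega^n_{t^n})\to Z'_t$ uniformly, in probability.
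\end{enumerate}
\end{thm}

\section{Clusters of unmarked vertices}\label{sec-clusters}

The goal of this section is the following proposition.

\begin{prop}\label{prop-small}
Fix $\delta>0$.
\begin{enumerate}
\item The maximal number of disjoint monochromatic paths of inner vertices in $\omega^n$ with diameter at least $\delta$ is tight.
\item For large $K$, w.h.p.\ every monochromatic path of unmarked inner vertices has diameter less than $\delta$.
\end{enumerate}
\end{prop}

We will cut a long path by a Boltzmann submap found with an independent percolation, and then apply Lemma~\ref{lem-cross}. We begin with some consequences of Theorem~\ref{thm-ghs}.

\begin{lem}\label{lem-generic}
Suppose that $(\M^n,X,\sigma)$ has the law of $(\M^n,X,\omega^n)$. Fix $\rho>0$ and finitely many numbers $s_i$. There is $\ep>0$ such that the following hold w.h.p.
\begin{enumerate}
\item[(a)] Every loop of $\sigma$ with diameter at least $\rho$ has area at least $\ep$ and stays at distance at least $\ep$ from the points $\xi^n(s_i)$.
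\item[(b)] The marked $\rho$-pivotal vertices of $\sigma$ are at distance at least $\ep$ from each other and from the boundary.
\end{enumerate}
\end{lem}
\begin{proof}
The statements depend only on the law, so we may take $\sigma=\omega^n$. Each CLE$_6$ loop winds around some open disk that it avoids, and it a.s.\ misses any given boundary point. This gives (a). Assertion (b) holds because the marked $\rho$-pivotal vertices converge to finitely many distinct points of $\D$.
\end{proof}

\subsection{Boltzmann submaps in a prescribed position}

Let $\tilde\omega$ be a Bernoulli-$\frac12$ coloring of $\M^n$, conditionally independent of everything else. A \emph{hole} is a maximal closed disk bounded by a simple cycle that is blue in $\tilde\omega$.

If the disks bounded by two blue cycles overlap without being nested, then the cycles share at least two vertices. The outer boundary of their union is then a blue cycle enclosing both. So holes have disjoint interiors. It follows that replacing the inside of a hole by another colored triangulation does not change the collection of holes. Since the Boltzmann weight factorizes, the holes are independent Boltzmann triangulations given the map with their interiors erased. (A hole of perimeter $2$ is conditioned to be nondegenerate, which affects only constants below.)

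\begin{lem}\label{lem-hole}
Let $U,U'\subset\D$ be closed rectangles with $U$ in the interior of $U'$. There is $c>0$ such that, with probability tending to $1$,
\[
\P[\text{some hole $T$ satisfies $U\subset T\subset U'$}\mid\cF]\ge c .
\]
\end{lem}
\begin{proof}
Consider the following event for a loop ensemble: at least two loops avoid $U$ and wind around it, and every loop that meets $U$ or winds around it lies in the interior of $U'$. This event is open for $\dl$. It has positive probability for CLE$_6$. To see this, use RSW on the triangular lattice to build nested red, blue and red circuits in a compact subannulus of $U'\setminus U$ away from $\partial U'$, with the outer circuit joined to the boundary by a red path. Then pass to the limit using \cite{CN}.

Apply the first assertion of Theorem~\ref{thm-hs} to two copies of $\tilde\omega$. By Remark~\ref{rmk-transfer}, $\E[F(\Gamma(\tilde\omega))\mid\cF]\to\E[F(\Gamma)]$ in $L^2$ for every bounded continuous $F$. So with probability tending to $1$, the event has conditional probability at least $c$ for $\Gamma(\tilde\omega)$.

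On the event, the second outermost loop around $U$ has blue on its outer side, so a blue cycle surrounds $U$. The hole containing this cycle is surrounded by a loop, because the boundary of $\M^n$ is red. Hence the hole lies in $U'$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop-small}}

We first reduce to crossings of rectangles. Suppose that a blue path of diameter at least $\delta$ stays within distance $r$ of $\partial\D$. Then it passes within $O(r)$ of one of finitely many points $\xi^n(s_i)$, chosen in advance to be sufficiently dense. So does the loop surrounding its cluster. For small $r$, Lemma~\ref{lem-generic}(a) rules this out w.h.p. Swapping all inner colors gives the same conclusion for red paths of inner vertices.

Hence there is $s>0$ such that w.h.p.\ every monochromatic path of inner vertices with diameter at least $\delta$ crosses one of finitely many fixed rectangles between its long sides. Each rectangle is congruent to $[0,5s]\times[-6s,6s]$, and in these coordinates
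\[
U=[2s,3s]\times[-7s,7s]\quad\text{and}\quad U'=[s,4s]\times[-8s,8s]
\]
lie in $\D$. The same holds for $\tilde\omega$. It suffices to treat one rectangle and one color.

For the first assertion we may replace $\omega^n$ by $\tilde\omega$. A hole between $U$ and $U'$ blocks every red crossing. By Lemma~\ref{lem-hole} and the BK inequality, the conditional probability of $k$ disjoint red crossings is at most $(1-c)^k$, with probability tending to $1$.

For the second assertion, take enough independent copies of $\tilde\omega$ that w.h.p.\ one of them has a hole $T$ with $U\subset T\subset U'$. This hole has macroscopic area. For one copy, let $m_i+2$ be the perimeters of the holes. Then
\[
\E\sum_i(m_i+1)^2\le C\,\E|\M^n|\le Cn .
\]
By \eqref{eq-vol}, the expected number of holes with perimeter at most $\delta_1\sqrt n$ and at least $yn$ inner vertices is at most $C\delta_1y^{-3/2}$. So for small $\delta_1$, w.h.p.\ the perimeter of $T$ lies in $[\delta_1\sqrt n,\sqrt n/\delta_1]$. The number of holes with such a perimeter is tight.

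Apply the boundary convergence in Theorem~\ref{thm-ghs} to each of these holes, and note that its graph distance dominates that of $\M^n$. We get $\delta_2>0$ such that, w.h.p., any two of its boundary vertices at distance at least $s$ are at least $\delta_2\sqrt n$ edges apart along its boundary. We can turn each hole into a quad in a bounded number of ways, depending only on its perimeter, so that all arcs have length at least $c\delta_2\sqrt n$ and every such pair of vertices lies in $A_2\times A_4$ for one of the quads.

Now make all marked vertices of $\omega^n$ red. This gives percolation with $n^{1/4}(p-\frac12)\to K/2$, independent of the holes given $\M^n$. By Lemma~\ref{lem-cross}, for large $K$ w.h.p.\ $f=1$ in all of the above quads. On the other hand, an unmarked blue crossing of the rectangle would contain an excursion inside $T$ between boundary vertices on opposite sides of $U$. These vertices are at distance at least $s$, so $f=0$ in one of the quads. Hence there is no such crossing. \qed

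\section{Scaling limit of the dynamics}\label{sec-limit}

The main step is the following stability statement. Let
\[
\Delta^n_\ep=\max\big\{\dl\big(\Gamma((\omega^n)^A),\Gamma((\omega^n)^{A'})\big):\ A,A'\subset X,\ A\cap X_\ep=A'\cap X_\ep\big\}.
\]

\begin{prop}\label{prop-stable}
For all $K,\delta>0$, we have $\lim_{\ep\to0}\limsup_{n\to\infty}\P[\Delta^n_\ep>\delta]=0$.
\end{prop}

\subsection{Relevant vertices are macroscopically pivotal}

\begin{lem}\label{lem-relpiv}
Make $\M^n$ a quad by cutting its boundary at the points $\xi^n(s_i)$, for fixed $0\le s_1<\dots<s_4<\mathfrak l$. For every $K$ there is $\ep>0$ such that w.h.p.\ $\cR\subset X_\ep$.
\end{lem}

In the proof, the alternating boundary colors are used only to define $f$. Loops and $\ep$-pivotal vertices always refer to the red boundary.

\begin{proof}
\emph{Step 1: recolorings are critical.} The ratio $\#\cV(\M^n)/n$ is tight and $q^4\le K^4/n$. So by Lemma~\ref{lem-rel}, w.h.p.\ $\#\cR\le k$ for some constant $k$. A \emph{recoloring} is a coloring that agrees with $\omega^n$ outside $\cR$.

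List $\cR$ in an order determined by the rooted map. For $B\subset\{1,\dots,k\}$, let $\sigma_B$ be obtained from $\omega^n$ by flipping the relevant vertices with indices in $B$. The set $\cR$ is determined by $\M^n$, $X$ and the unmarked colors. Given these, the marked colors are fair coins. Therefore $(\M^n,X,\sigma_B)$ has exactly the law of $(\M^n,X,\omega^n)$. The same is true for the \emph{swap} of $\sigma_B$, in which all inner colors are reversed. By a union bound over $B$, Lemma~\ref{lem-generic} holds simultaneously for all recolorings and their swaps.

\emph{Step 2: four arms imply pivotality.} Let $\sigma$ be one of these colorings. Suppose that $v\in\cR$ has four disjoint arms of alternating colors, each with diameter at least $\rho$. The red arms may use the boundary. By planarity, the two arms of at least one color are not connected in that color in $\M^n\setminus\{v\}$. Say this color is blue; the other case is the same.

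When $v$ is red, the two blue arms lie in different clusters, and two different loops separate these from the cluster of $v$. When $v$ is blue, a loop separates the cluster of $v$ from a red arm. Each of these three loops crosses an edge at $v$, so it is present for only one color of $v$. Each separates two arms, so it has diameter at least $\rho$. By Lemma~\ref{lem-generic}(a), there is $\ep=\ep(\rho)$ such that w.h.p.\ every such $v$ is $\ep$-pivotal for $\sigma$.

\emph{Step 3: separation.} Let $v\in\cR$ be pivotal for $f$ in a recoloring $\sigma$. It has four alternating arms through inner vertices to $A_1,\dots,A_4$. At least one blue arm is macroscopic, and so is the loop surrounding it. By Lemma~\ref{lem-generic}(a), the vertex $v$ is at macroscopic distance from the four corners. It is therefore at macroscopic distance from $A_2\cup A_4$ or from $A_1\cup A_3$.

In the first case, prolonging the red arms along $A_1$ and $A_3$ gives four macroscopic arms in $\sigma$. In the second case, prolonging the other two arms along $A_2$ and $A_4$ gives four macroscopic arms in the swap of $\sigma$. In both cases, Step 2 and Lemma~\ref{lem-generic}(b) show that $v$ is at macroscopic distance from the boundary. So the four original arms are macroscopic. Using Step 2 and Lemma~\ref{lem-generic}(b) again, we find $\rho>0$ such that w.h.p.\ the following holds.
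\begin{quote}
$(*)$ In every recoloring, the relevant vertices that are pivotal for $f$ are at distance more than $2\rho$ from each other and from the boundary.
\end{quote}

\emph{Step 4: returning to $\omega^n$.} Let $v\in\cR$. Since $f$ ignores the colors on $X\setminus\cR$, the vertex $v$ is pivotal for $f$ in some recoloring $\sigma$. It is then also pivotal in $\sigma^v$. Let $u\ne v$ be a relevant vertex within distance $2\rho$ of $v$. By $(*)$, the vertex $u$ is pivotal in neither $\sigma$ nor $\sigma^v$. Thus
\[
f(\sigma^u)=f(\sigma)\ne f(\sigma^v)=f(\sigma^{\{u,v\}}),
\]
and $v$ is still pivotal in $\sigma^u$. Repeating this, we reach a recoloring in which $v$ is pivotal and which agrees with $\omega^n$ within distance $2\rho$ of $v$. So $v$ has four alternating arms of diameter at least $\rho$ in $\omega^n$. Step 2 gives $v\in X_\ep$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop-stable}}

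Increasing $K$ can only increase $\Delta^n_\ep$. By Proposition~\ref{prop-small}, we may therefore assume that w.h.p.\ all monochromatic paths of inner vertices outside $X$ have diameter less than $\delta$. We show that w.h.p.\ $\Delta^n_\ep\le C\delta$, with $C$ universal.

\emph{Step 1: shielding a boundary arc.} Let $B$ be a boundary arc with $\lfloor\beta\sqrt n\rfloor$ vertices. Apply the second case of Lemma~\ref{lem-cross} to $\omega^n$ with $X$ made blue, taking $B$ as the second arc and the two adjacent quarters of the boundary as the red arcs. For small $\beta$, w.h.p.\ a red path avoiding $X$ joins these two quarters through inner vertices. Its diameter is at most $\delta+o(1)$. So it cuts off a region $O$ of diameter at most $C\delta$ that contains $B$. For any coloring of $X$, changing the boundary colors on $B$ affects only the interfaces inside $O$.

\emph{Step 2: the skeleton exists.} Divide $B$ into three arcs $A_2,A_3,A_4$ of comparable lengths, and let $A_1$ be the rest of the boundary. Choose $\delta'<\delta$ so that w.h.p.\ each of the four arcs has diameter at least $100\delta'$. Run the clocks up to a larger time $K'$, obtaining marks $X'\supset X$ of density $q'$. By Proposition~\ref{prop-small}, we can choose $K'$ so that w.h.p.\ all monochromatic paths of inner vertices outside $X'$ have diameter less than $\delta'$. Define $f$, $\cR$ and the islands using this quad and the marks $X'$. We check the hypotheses of Lemma~\ref{lem-skeleton}.

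There is no unmarked crossing of either color, so $f$ is not constant. By Lemma~\ref{lem-relpiv}, there is $\ep>0$ such that w.h.p.\ all relevant vertices are $\ep$-pivotal for $\omega^n$. By Lemma~\ref{lem-generic}(b), they are at macroscopic distance from each other. In particular no two are adjacent, and there is $\rho>0$ such that w.h.p.\ every essential island has $d^n$-diameter at least $\rho$.

By Proposition~\ref{prop-small}, the number of red islands with $d^n$-diameter at least $\rho$ is tight. Any three of them have at most two common neighbors, because $K_{3,3}$ is not planar. So the set of vertices adjacent to three such islands has tight size. This set is determined by $\M^n$ and the set of unmarked red vertices. Given these, each other inner vertex is marked with probability at most $2q'\to0$. Hence w.h.p.\ no marked vertex is adjacent to three essential red islands. The same argument applies to blue islands, so the skeleton $\Sigma$ exists.

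\emph{Step 3: its faces are small.} Every island except that of $A_1$ has diameter at most $C\delta$. So it suffices to consider a face whose red side runs along the tree containing $A_1$. If this side misses $A_1$, it has diameter less than $\delta'$. Otherwise it consists of a subarc $J\subset A_1$ and parts of subtrees hanging from $J$, each of diameter less than $2\delta'$. Both ends of $J$ are within $3\delta'$ of the blue side of the face. The blue side lies within $2\delta'$ of a single point, of $A_2$, or of $A_4$. By the choice of $\delta'$, the arc $J$ has length at most $C\delta'$. Hence every inner face of $\Sigma$ has diameter at most $C\delta$.

\emph{Step 4: conclusion.} Let $A,A'\subset X$ agree on $X_\ep$. Since $\cR\cap X\subset X_\ep$, the colorings $(\omega^n)^A$ and $(\omega^n)^{A'}$ agree on $\cR$. Give both of them the boundary colors of the quad. By Lemma~\ref{lem-skeleton}, their interfaces cross the same edges of $\Sigma$ in the same order, passing through the same faces. All other loops lie inside single faces. This matches the interfaces within distance $C\delta$. By Step 1, restoring the red boundary changes only interfaces inside $O$. So $\Delta^n_\ep\le C\delta$. \qed

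\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{thm-precise}]
Let $\Delta_\ep$ be the supremum of $\dl(\Gamma^A,\Gamma^{A'})$ over finite sets $A,A'\subset\cX$ that agree on $\cX_\ep$. Apply Lemma~\ref{lem-finite} to the subsets of $\cX_{\ep'}$ and let $\ep'\to0$. This gives
\[
\P[\Delta_\ep>\delta]\le\liminf_{n\to\infty}\P[\Delta^n_\ep>\delta].
\]
By Proposition~\ref{prop-stable} and monotonicity in $\ep$, we have $\Delta_\ep\to0$ a.s. The first assertion follows by completeness, and $\dl(\Gamma^A,\Gamma^{A\cap\cX_\ep})\le\Delta_\ep$ for all $A\subset\cX$.

By the choice of coupling and Lemma~\ref{lem-finite}, the following holds with probability tending to $1$. For all $t\le K$, the vertices of $X_\ep$ at which $\omega^n_t$ differs from $\omega^n$ correspond to $A_t\cap\cX_\ep$. The analogous statement holds for all $|\lambda|\le K$. So each supremum in the second assertion is at most $\Delta^n_\ep+\Delta_\ep+o(1)$. Let $n\to\infty$ and then $\ep\to0$.

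The limiting processes are locally uniform limits of right-continuous step functions that jump at Poisson times. They are therefore c\`adl\`ag and a.s.\ continuous at each fixed time. In particular $\Gamma(\omega^n_{t^n})\to\Gamma_t$ in probability. By stationarity and Remark~\ref{rmk-transfer},
\[
\big(H,\Gamma_t,\eta(\omega^n_{t^n}),Z(\omega^n_{t^n})\big)\to(H,\Gamma,\eta',Z')\quad\text{in law}.
\]
The first two coordinates on the left do not depend on $n$, and in the limit the last two are a measurable function of the first two. Hence the last two coordinates converge in probability to this function of $(H,\Gamma_t)$.
\end{proof}

Theorem~\ref{thm-dyn} follows at once, and so does the convergence in Theorem~\ref{thm-nc}, including its first case. The second case is Proposition~\ref{prop-small}, by monotonicity in $p$ and the symmetry between the colors.

\section{Consequences of the main result}\label{sec-cons}

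\subsection{The noise sensitivity threshold}

\begin{proof}[Proof of Corollary~\ref{cor-noise}]
If all gaps are finite, the convergence follows from stationarity and Theorem~\ref{thm-precise}. Otherwise let $s_j$ be the last infinite gap. Take a bounded continuous function of the decorated maps and walks at times $t^n_{j+1},\dots,t^n_k$. Let $g_n(\M^n,\sigma)$ be its conditional expectation given the map and the coloring $\sigma$ at time $t^n_{j+1}$. By Theorem~\ref{thm-precise}, $g_n(\M^n,\omega^n)$ converges in $L^2$ to the analogous continuum function $g(H,\Gamma)$.

Fix $\zeta>0$. Choose bounded continuous functions $F(H,\Gamma)$ and $\chi(H)$ within $\zeta$ of $g$ and $\E[g\mid H]$ in $L^2$. Let $u_n=F(\M^n,\Gamma(\sigma))-\chi(\M^n)$. Let $\mathcal L$ and $\mathcal L_\ep$ be the generators of the full dynamics and of the cutoff dynamics in Theorem~\ref{thm-hs}, acting on $L^2$ of the law of $(\M^n,\omega^n)$. Whether $v$ is $\ep$-pivotal does not depend on the color of $v$. So both generators are self-adjoint, and $-\mathcal L\ge-\mathcal L_\ep\ge0$.

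By Theorem~\ref{thm-hs} and the ergodic theorem, we can choose $N$ and then $\ep$ so that, for large $n$, the average of $u_n$ along the cutoff dynamics at times $\tau,\dots,N\tau$ has $L^2$ norm at most $3\zeta$. The spectral measure of $u_n$ for $-\mathcal L_\ep$ then gives mass at most $9e\zeta^2$ to $[0,1/(N\tau)]$. Since inversion reverses the order of positive operators,
\[
\|e^{t\mathcal L}u_n\|_2^2\le\langle u_n,(1-2t\mathcal L)^{-1}u_n\rangle\le\langle u_n,(1-2t\mathcal L_\ep)^{-1}u_n\rangle\le9e\zeta^2+\frac{N\tau}{2t}\|u_n\|_2^2 .
\]
Take $t=t^n_{j+1}-t^n_j\to\infty$. We get $\limsup_n\|e^{t\mathcal L}g_n-\chi(\M^n)\|_2\le C\zeta$. By the Markov property, in any subsequential limit the last block is conditionally independent of the earlier blocks given $H$. Induction on the number of blocks identifies the limit.

For the last statement, take a bounded continuous $F$ such that $F(H,\Gamma)$ is not a function of $H$, and let $b(s)=\E[F(H,\Gamma_0)F(H,\Gamma_s)]$. By reversibility, $b$ is a pointwise limit of Laplace transforms of positive measures. It is continuous at $0$, so it is itself such a transform. The previous paragraph and a diagonal argument give $b(\infty)=\E[\E[F\mid H]^2]<b(0)$. Hence $b(\infty)<b(s)<b(0)$ for $0<s<\infty$. This excludes both equality and conditional independence.
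\end{proof}

\subsection{Quad crossings}

The processes of \cite{GHSS} take values in the compact metrizable space of \cite{SS}, whose points are closed hereditary sets of topological quads in $\D$. Given a finite family of disjoint Jordan loops, call a point red if an even number of loops surround it, and blue otherwise. Let $\mathcal Q$ be the set of topological quads crossed by the closure of the red set.

\begin{lem}\label{lem-quad}
The map $\mathcal Q$ is uniformly continuous for $\dl$. Consequently it extends to the limiting loop ensembles, and the second assertion of Theorem~\ref{thm-precise} also holds for quad crossings.
\end{lem}
\begin{proof}
Otherwise there are two sequences of families at distance tending to $0$ whose images under $\mathcal Q$ have different limits. Take a quad that belongs only to the first limit. Slightly easier quads are then eventually crossed in the first sequence and not in the second. After a homeomorphism of the plane, we obtain the following for large indices. The first family has a simple red path $P$ crossing $[-5,5]\times(-2,2)$ horizontally. The second has a simple blue path $P'$ crossing $(-2,2)\times[-5,5]$ vertically. Matched loops $\gamma,\gamma'$ satisfy $|\gamma-\gamma'|<1$, and unmatched loops have diameter less than $1$.

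Extend $P$ by two horizontal rays and $P'$ by two vertical rays. Let $y$ and $x$ be the signed distances to these two curves, positive above and to the right respectively. For a matched pair, the closed curve $(x\circ\gamma',y\circ\gamma)$ avoids the origin. Its crossings of the positive horizontal axis are the crossings of the right ray by $\gamma$. Its crossings of the positive vertical axis are the crossings of the top ray by $\gamma'$. Computing its winding number in these two ways shows that $\gamma$ surrounds $P$ if and only if $\gamma'$ surrounds $P'$. So $P$ and $P'$ have the same color, a contradiction.
\end{proof}

\begin{remark}\label{rmk-ldp}
Let $h$ be the field of the quantum disk. It is shown in \cite{HS} that $\nu$ is a constant multiple of the Gaussian multiplicative chaos $e^{h/\sqrt6}$ over the Euclidean pivotal measure of $\Gamma$. The processes of \cite{GHSS} are obtained by flipping finitely many Poisson points with this intensity and then removing the cutoff. Since $\Delta_\ep\to0$, the form of the cutoff does not matter. Thus, up to a linear change of time, $\mathcal Q(\Gamma_t)$ and $\mathcal Q(\Gamma^\nc_\lambda)$ are Liouville dynamical percolation and its near-critical version, with parameter $1/\sqrt6$. This identification is not used in the proofs above.
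\end{remark}

\end{document}
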